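# Long-time derivation of the inelastic Boltzmann equation from inelastic hard spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Boltzmann equation of granular gases from deterministic inelastic hard spheres in the Boltzmann–Grad limit. The result holds in every dimension $d\ge2$, for every constant restitution coefficient in $(0,1)$, and on every time interval on which the kinetic equation has a continuous solution with a Gaussian bound. It does not depend on the local rule used to continue the motion after inelastic collapse. For spatially homogeneous data it holds for all times, and in dimension three it gives Haff's cooling law for the particle system.

## 1. Introduction

### The model

Fix $d\ge2$ and $\alpha\in(0,1]$. Balls of diameter $\varepsilon$ move on $\mathbb T^d$, and $\mu=\varepsilon^{1-d}$. A collision with unit normal $\omega$ produces the velocities
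$$v'=v-\tfrac{1+\alpha}2((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+\tfrac{1+\alpha}2((v-v_*)\cdot\omega)\omega. \tag{1}$$
Let $({}'v,{}'v_*)$ be the preimage of $(v,v_*)$. The inelastic Boltzmann equation is
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q=Q^+-Q^-, \tag{2}$$
where
$$Q^+(F,G)=\alpha^{-2}\!\iint F({}'v)G({}'v_*)((v_*-v)\cdot\omega)_+\,d\omega\,dv_*,$$
$$Q^-(F,G)=F(v)\!\iint G(v_*)((v_*-v)\cdot\omega)_+\,d\omega\,dv_* .$$

Rule (1) need not define a global motion: infinitely many collisions can occur in finite time, in a stable way [7]. We therefore allow any *admissible dynamics*. This is a family of maps $\Phi_t$, $t>0$, on finite configurations with $|x_i-x_j|\ge\varepsilon$, jointly Borel in time and configuration, with the following properties.

- **(D1)** $\Phi$ is a semigroup, commutes with relabelling, and $x_i(t)=x_i+\int_0^tv_i$.
- **(D2)** The kinetic energy does not increase.
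- **(D3)** $\Phi$ is covariant under translations and Galilean boosts.
- **(D4)** If two configurations, evolved separately, stay at distance $>\varepsilon$ on $[0,t]$, then their union evolves on $[0,t]$ as the union of the two evolutions.
- **(D5)** One ball moves freely. Two balls not initially in contact move freely between contacts and obey (1) at non-grazing contacts.

Here is an example, which agrees with the usual motion until the first collapse or multiple collision. Apply (1) to binary collisions. Whenever three or more balls form a connected component of the contact graph, give them all their mean velocity.

This rule is global. At an accumulation time of collisions the positions converge. Each limiting contact component was isolated shortly before, so its momentum is well defined and the rule applies. Each such time permanently attaches new balls, so there are only finitely many of them.

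The initial configuration $\xi_0$ is the Poisson process of intensity $\mu f_0$, conditioned on having no overlaps. Correlation functions are densities of factorial moment measures with respect to $(\mu\,dz)^{\otimes n}$. Those of $\xi_0$ are at most $f_0^{\otimes n}$.

### Results

**Theorem 1.** *Let $T,\beta>0$. Let $f\ge0$ be a continuous mild solution of (2) on $[0,T]\times\mathbb T^d\times\mathbb R^d$, with $f(0)=f_0$ and $f\le C_0e^{-2\beta|v|^2}$. For each $\varepsilon$ choose any admissible dynamics. Then, for every $t\in[0,T]$ and every Borel $\psi$ with $|\psi|\le1+|v|^2$,*
$$\lim_{\varepsilon\to0}\ \mathbb E\Big|\frac1\mu\sum_i\psi(z_i(t))-\int f(t)\psi\,dz\Big|=0 .$$
*For every $n$, the $n$-th factorial moment measure at time $t$, divided by $\mu^n$, converges to $f(t)^{\otimes n}$ in total variation.*

Every continuous $f_0\ge0$ with a Gaussian bound has such a solution for a time depending only on that bound. This follows from (3) below by the usual fixed point argument with a decreasing Gaussian weight [1, Appendix A].

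**Corollary 2.** *Let $\alpha<1$, and let $f_0=f_0(v)$ be a continuous probability density with a Gaussian upper bound. Then the conclusions of Theorem 1 hold for every $t\ge0$. If $d=3$ and $\int vf_0=0$, there are $c,C>0$ such that, for all $t\ge 0$,*
$$\frac c{(1+t)^2}\le\lim_{\varepsilon\to0}\frac1\mu\sum_i|v_i(t)|^2\le\frac C{(1+t)^2},$$
*where the limit is in probability.*

### Previous work

For elastic spheres, Lanford [10] proved the limit for short times. Deng, Hani and Ma [4] reached the whole regular lifespan; see also Hua [9]. The long-time theorem has been extended to short-range potentials by OpenAI [12] and by Deng, Jiang and Wu [5]. All these flows are reversible and preserve energy and volume.

For $\alpha<1$ even the short-time theorem was open. The problem is stated by Dolmaire and Velázquez [7] and discussed again in [3]. The best derivation I know is that of the *linear* equation from a Lorentz gas with fixed scatterers, by Dolmaire and Nota [6]. Haff's law was proved for equation (2) by Mischler and Mouhot [11].

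The new results are Theorem 1 for $\alpha<1$ and Corollary 2. For $\alpha=1$ the argument recovers a qualitative form of the known theorem. We obtain no rate of convergence.

### Method

We use the key idea of Bodineau, Gallagher, Saint-Raymond and Simonella [1], in its forward-in-time form [2]. Correlations are carried by connected dynamical clusters. One integrates a cluster by moving its subclusters rigidly, in the order in which they join. Each junction costs $1/\mu$ times a factor controlled by mass and energy, and the clusters are summed in a generating function. None of this needs reversibility or a bound on the number of collisions.

Collision clusters are summable only for short times. We apply the idea instead to the clusters on which the true gas *disagrees* with a reference gas of bounded collision depth, in the spirit of the disagreement percolation of van den Berg and Maes. Sections 4–6 show that the reference gas is nearly Poisson when tested on slightly more than $\log(1/\varepsilon)$ particles. Section 7 shows that disagreement clusters in a Poisson gas are rare and have exponential tails on all of $[0,T]$.

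Throughout, $M(v)=e^{-\beta|v|^2}$ and $F^Z=\prod_{z\in Z}F(z)$.

## 2. The reference gas

Choose $R\ge1$ and $h=T/K$ with $8Rh<1$. They stay fixed as $\varepsilon\to0$. Put $t_k=kh$ and call $[t_k,t_{k+1}]$ *step $k$*.

A state is *slow* if $|v|\le R$. Two states are *adjacent* if their free paths of duration $h$ come within distance $\varepsilon$. An adjacent pair is *regular* if its first contact is non-grazing and occurs in $(0,h)$, and its four incoming and outgoing velocities are slow.

Define a map $\Psi$ on finite configurations. First discard the states that are not slow. Among the remaining states:

- a state adjacent to no other moves freely for time $h$;
- a regular pair adjacent to no other state follows the two-ball motion for time $h$;
- every other state is discarded.

The *reference gas* is $\xi_{k+1}=\Psi(\xi_k)$.

The motion of a regular pair is injective and has Jacobian $\alpha^2$: one factor comes from the normal velocity and one from the flux. For slow $z=(x,v)$ we define a signed kernel $B(z;dY)$, where $Y$ consists of a *core* and *loss particles*. The core is either $(x-hv,v)$, with weight one, or a regular pair
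$$\big(x-(h-t)v-t\,{}'v,\ {}'v\big),\qquad\big(x-(h-t)v+\varepsilon\omega-t\,{}'v_*,\ {}'v_*\big),$$
with weight $\alpha^{-2}((v_*-v)\cdot\omega)_+\,dt\,d\omega\,dv_*$. To the core we add $m\ge0$ slow loss particles $W$, each adjacent to a core particle, with weight $(-\mu)^m\,dW/m!$.

Let $g_0$ be the one-point function of $\xi_0$. It equals $f_0(1+O(\varepsilon))$. Put $g_{k+1}(z)=\int B(z;dY)\,g_k^Y$ for slow $z$, and $g_{k+1}(z)=0$ otherwise.

**Lemma 3.** *Let $\theta\in(0,1]$. If $R$ is large, then $h$ small, then $\varepsilon$ small, we have $|g_k-f(t_k)|\le\theta M$ for all $k\le K$.*

*Proof.* Let $\|F\|=\sup|F|/M$. Since $|{}'v|^2+|{}'v_*|^2\ge|v|^2+|v_*|^2$,
$$|Q^\pm(F,G)|\le C\|F\|\,\|G\|\,(1+|v|)M. \tag{3}$$
Let $d_k=\|(g_k-f(t_k))1_{|v|\le R}\|$, and suppose $d_k\le1$. We make three approximations in the formula for $g_{k+1}$.

1. The sum over loss particles is an exponential. Expanding it to first order in $h$ costs $C_Rh^2+o(1)$.
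2. In the quadratic terms, replace $g_k$ by $f(t_k)$ and remove the speed cutoffs. By (3) this costs $CRh(d_k+e^{-\beta R^2})$.
3. Removing the shifts $\varepsilon\omega$ costs $o(1)$, by uniform continuity.

Writing $S_t$ for free transport, what remains is
$$S_hg_k+\int_0^hS_{h-t}Q(S_tf(t_k),S_tf(t_k))\,dt.$$
We have $\|f(t_k+t)-S_tf(t_k)\|\le Ct$, so Duhamel's formula gives
$$d_{k+1}\le(1+CRh)d_k+CRhe^{-\beta R^2}+C_Rh^2+o(1).$$
Hence $d_k\le Te^{CRT}(CRe^{-\beta R^2}+C_Rh)+o(1)$. Finally, $f\le C_0e^{-\beta R^2}M$ for $|v|>R$. ∎

## 3. Disagreement clusters

An *entry* is a pair $(k,z)$, where $k$ is its *level*, and $z$ is slow if $k\ge1$. A *list* is a finite set of entries. Functions such as $g$ and $f$ are evaluated on entries at their level. The *size* of a list is
$$s(Z)=\sum_{Z}(1+|v|^2).$$
Let $\nu$ be the measure $\sum_n\mu^n\,dZ/n!$ on lists, including the sum over levels.

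A list generates two systems, by inserting each entry at time $t_k$. The *real system* evolves by $\Phi$; the list is *valid* if no insertion creates an overlap. The *shadow system* evolves by $\Psi$.

In each step, every inserted entry has a real *track*, namely its trajectory. Unless its shadow has already been discarded, it also has a shadow track, namely the free path of its shadow state. Two entries are in *contact* if tracks of theirs in the same step come within distance $\varepsilon$ at the same time.

By (D4) and the definition of $\Psi$, the parts of any partition of a list evolve separately until the first contact between them.

Divide each step into *slots* of equal length $\tau\in[\varepsilon,2\varepsilon]$. *Stage $j$* is the end of the $j$-th slot, counted from time zero. The *components* of a list at stage $j$ are those of the graph of contacts up to that stage. At the opening stage of step $k$, entries of level $k$ are singleton components.

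By (D2), at every time each speed is at most $\sqrt{s(Z)}$, and the sum of $1+|\dot x|$ over all tracks is at most $4s(Z)$. The $\varepsilon$-neighbourhood of a curve of length $l$ has volume at most $C\varepsilon^{d-1}(\varepsilon+l)$. So for two lists evolved separately,
$$\big|\{y\in\mathbb T^d:\ Z\text{ and }Z'+y\text{ touch in a given slot}\}\big|\le\frac{C\tau}\mu\,s(Z)s(Z'). \tag{4}$$

Let $V_j(Z)$ be the set of slow entries $(k,z)$ whose free path in step $k$ touches a track of $Z$ by stage $j$. By (4), $\mu|V_j(Z)|\le C_R\,s(Z)$.

A list is *basic in step $k$* if it is one slow entry of level $k$ or a regular pair of level $k$. It is *reduced in step $k$* if it is valid, its levels are at most $k$, and at the end of each earlier step none of its components was basic in that step.

We now construct random reduced lists $L_k$. Let $L_0=\xi_0$, at level zero. At the end of step $k$, replace each basic component of $L_k$ by its final states, entered at level $k+1$. This gives $L_{k+1}$.

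The maps $\Phi_h$ and $\Psi$ agree on basic lists. By induction, the real system of $L_k$ in step $k$ is the true gas, and its shadow system is the reference gas. Let $D$ be the total size of the non-basic components at the end of the last step. For $|\psi|\le1+|v|^2$,
$$\Big|\sum_i\psi(z_i(T))-\sum_{z\in\xi_K}\psi(z)\Big|\le2D. \tag{5}$$
We must show that $D/\mu$ is small.

Given a set $V$ of slow entries, we *draw* a list $H$ as follows. Start from $\xi_0$. At each $t_k$, remove the level-$k$ entries of $H$, which must be present. Next remove all remaining particles that lie in $V$, and then apply $\Psi$. The draw is *clean* if the second removal is always empty.

**Lemma 4.** *If $Z$ is a union of components of $L_k$ at stage $j$, and $V\subset V_j(Z)$, then $Z$ can be drawn cleanly.*

*Proof.* By induction on $k'\le k$, the gas after the first removal at $t_{k'}$ is $\xi_{k'}$ minus the shadow system of $Z$. Its particles belong to other components of $L_{k'}$, so they are not in $V$. If $k'<k$, they are also not adjacent to the shadow of $Z$, so $\Psi$ acts separately on the two sets. The next entries of $Z$ come from basic components of $L_{k'}$ and are therefore present. ∎

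## 4. Geometric tools

In Sections 4–6, constants may depend on $R,h,\theta$. Put
$$\lambda=\log(1/\varepsilon),\qquad\ell=\log\lambda,\qquad S=\lambda\ell .$$
Two curves *$r$-meet* if they are within distance $r$ at a common time. All curves below have speed at most $\lambda^C$.

**Lemma 5.** *Let $\varrho=\varepsilon^\gamma$ with $0<\gamma\le1/6$. Let $u$ be a random vector with $|u|\le\lambda^C$ and $\mathbb P(u\in A)\le C|A|^{1/d}$ for all Borel $A$. Let $y$ be a curve in $\mathbb T^d$ on an interval $I\subset[0,T]$, and let $t\in[0,T]$. Suppose either that $\operatorname{dist}(t,I)\ge\varrho$, or that $t\in I$ and $|y(t)|\ge\varrho/2$. Then*
$$\mathbb P\big(\exists t'\in I:\ |y(t')-(t'-t)u|\le4\varrho^3\big)\le\varepsilon^c .$$

*Proof.* In both cases such a time satisfies $|t'-t|\ge\varrho\lambda^{-C}$. Use a time grid of mesh $\varrho^3\lambda^{-C}$. Each grid time confines $u$ to $\lambda^C$ balls, one for each periodic image, of radius $\lambda^C\varrho^2$. The total volume is at most $\lambda^C\varrho^{2d-3}\le\lambda^C\varrho$. ∎

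Call a random line *emitted* from a parent curve in step $k$ if the following hold. It passes within $\lambda^C\varepsilon$ of the parent at a time that is uniform in the step, or uniform among the starts of its slots. Its velocity is independent of that time and is as in Lemma 5. The lemma gives:

**(E)** An emitted line $2\varrho^3$-meets a given curve at a time $\le t_k$ with probability at most $\varepsilon^c$. The same bound holds for times in step $k$ if the curve is defined throughout the step and does not $\varrho$-meet the parent there.

There are two examples. First, the measure $\mu\,dz$ on slow states touching a given curve in step $k$ is at most $\lambda^C$ times the law of an emitted line. To see this, choose uniformly a slot, a slow velocity, and a position within $\lambda^C\varepsilon$ of the curve at the start of the slot.

Second, the measure on two-particle cores in $B$ is at most a constant times the law in which $t$, $\omega$ and $v_*-v\in B_{2R}$ are uniform. Both ${}'v-v$ and ${}'v_*-v$ are then rotation invariant, and their moduli have bounded densities. Their densities are thus at most $C|u|^{1-d}$, so both core lines are emitted from the line of $z$. Their relative velocity has a bounded density, so Lemma 5 also applies to their meeting each other by time $t_k$.

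We also use a union bound:

**(U)** Among at most $\lambda^C$ successive trials, each with conditional probability at most $\varepsilon^c$, at least $q$ succeed with probability at most $\varepsilon^{cq/2}$.

For large $q$, (U) survives a further union bound over an $\varepsilon$-net of lines or Galilean transformations, since such a net has at most $\varepsilon^{-2d-1}$ elements. The factor $2$ in (E) absorbs the error of the net.

## 5. Correlations of the reference gas

Fix a family $\Gamma$ of at most $\lambda^2$ curves of speed at most $\lambda$, each defined on one step. Let $V$ be a set of slow entries, each touching a curve of $\Gamma$ in its own step.

Let $\rho(H)$ be the density, with respect to $\nu$, of the expected number of lists that can be drawn. Define the correlation errors, as in Pulvirenti–Simonella [13], by
$$E(H)=\sum_{H'\subset H}(-g)^{H\setminus H'}\rho(H'),\qquad\text{so that}\qquad\rho(H)=\sum_{H'\subset H}g^{H\setminus H'}E(H').$$
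Statements about densities hold almost everywhere, with null sets independent of $\Gamma$.

**Lemma 6 (rough bound).** *Let $n\ge2$, $|H|\le n$ and $\mu|N|\le n$, where $N$ is a set of slow entries that may depend on $H$. Suppose that $N\subset V$, or that $N$ lies in a single level not below any level of $H$. Then*
$$\sum_{m\ge0}\frac{(2\mu)^m}{m!}\int_{N^m}(\rho+|E|)(H\cup W)\,dW\le(Cn)^{Cn}M^H .$$

*Proof.* Each particle has at most $2^K$ initial ancestors, and each initial particle has at most $2^{K+1}$ descendants over all levels. Tracing $H$ back to time zero gives at most $(Cn)^{Cn}$ collision patterns.

Fix a pattern. Follow each ancestor until it is drawn or, failing that, until the end of the step of its last collision in the pattern. Change variables to these final states; the Jacobian is at least $\alpha^{Cn}$. An undrawn final state has just collided with a partner, so it ranges over a volume at most $C/\mu$ once the drawn and later states are fixed. The initial correlation functions are at most $f_0^{\otimes}$, and $M\ge c$ on slow states. Hence $\rho(H)\le(Cn)^{Cn}M^H$.

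Let $X$ count the undrawn particles in $N$. The series for $\rho$ is the density of $H$ weighted by $3^X$. At most $Cn$ of these particles share an ancestor with $H$. So if $X\ge Cn+Ci$, a greedy choice gives $i$ of them whose ancestors are disjoint from each other and from those of $H$. The same change of variables bounds the density on this event by $(Cn)^{Cn}M^H(Cn)^i/i!$. Multiply by $3^{Cn+C(i+1)}$ and sum over $i$. The bound for $E$ follows from its definition and $g\le CM$. ∎

The *ray* of an entry $(k,(x,v))$ is the curve $x-(t_k-t)v$ on $[0,t_k]$. We compare it only with curves of $\Gamma$ from steps before $k$.

A list is *$r$-free* if none of its rays $r$-meets another of its rays or a curve of $\Gamma$. Its *degeneracy* $\deg_r(H)$ is the maximum, over one additional slow line, of the number of its rays that $r$-meet another ray, a curve of $\Gamma$, or that line.

**Proposition 7.** *Let $r_k=\varepsilon^{27^{-k}/2}$. The following hold for lists $H$ with levels at most $k$, for small $\varepsilon$, uniformly in $\Gamma$ and $V$.*

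*(a) For every $a\ge1$ there is $b$ such that, if $\ell^b\le|H|\le\lambda\ell^a$ and $\deg_{r_k}(H)\le\ell^a$, then $|E(H)|\le\exp(-\lambda\ell^a)$.*

*(b) For every $\gamma\in(0,1)$, if $1\le|H|\le\lambda^\gamma$ and $H$ is $r_k$-free, then $|E(H)|\le\exp(-\lambda^\gamma)$.*

*Proof.* We use induction on $k$.

**Level zero.** The Mayer expansion [14] gives
$$\rho(H)=f_0^H\,1_{\rm no\ overlap}\exp\Big(-\sum_{m\ge1}\frac{\mu^m}{m!}\int\varphi_m\,1_{\{\text{some }x_i\text{ is within }\varepsilon\text{ of }H\}}\,f_0^{\otimes m}\Big).$$
The Ursell function $\varphi_m$ is bounded in modulus by the number of spanning trees of the overlap graph [1, Chapter 2]. So the clusters of $m$ points touching a given ball contribute at most $(C\varepsilon)^m$.

If $z$ is at distance more than $\varepsilon^{1/2}$ from $H'$, a cluster touching both has at least $\varepsilon^{-1/2}/2$ points. Therefore
$$\rho(H'\cup z)=\rho(H')g_0(z)\big(1+O(e^{-\varepsilon^{-1/2}})\big).$$
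In (a) with $b=a+1$, and in (b), $H$ contains such an isolated point. Thus $|E(H)|\le C^{|H|}e^{-\varepsilon^{-1/2}}$.

**The recursion.** Write $H=U\cup Z$, where $Z$ has level $k+1$ and $U$ has lower levels. Call the entries of $Z$ *roots*. Inclusion–exclusion for the isolation condition in $\Psi$ gives
$$\rho(U\cup Z)=\int B^V(Z;dY)\,\rho(U\cup Y).$$
In the kernel $B^V$, each root either receives a core as in $B$, or is paired with another root. In the second case the two roots are the output of a regular pair, which is their core and has weight $\alpha^{-2}$. Different cores are non-adjacent and avoid $V$. Loss particles range over the slow states outside $V$ adjacent to some core. It follows that
$$E(U\cup Z)=\sum_{Z'\subset Z}(-g)^{Z\setminus Z'}\int B^V(Z';dY)\sum_{I\subset Y}g^{Y\setminus I}E(U\cup I). \tag{6}$$

We prove (a). Below, *few* means at most $\ell^{C}$, with $C$ depending on $a$ but not on $b$. By Lemma 6, the terms of (6) with $|I|>\lambda\ell^{a+2}$ total at most $\exp(-c\lambda\ell^{a+2})$. We discard them.

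**Cancellation.** Put $\sigma_0=r_{k+1}$ and $\sigma_{i+1}=\sigma_i^3$, so that $\sigma_3=r_k$. Let $Z_*$ consist of the few roots that $\sigma_0$-meet another ray or $\Gamma$, and let $Z_\circ=Z\setminus Z_*$. Only roots in $Z_*$ can be paired.

Fix $Z'\cap Z_*$, and call the output of its kernel *family $0$*. Give each $z\in Z_\circ$ its own family $Y_z$, with kernel $B(z;dY_z)$. For $z\notin Z'$ we do this by writing $g(z)=\int B(z;dY_z)g^{Y_z}$.

Order the families, with family $0$ first. Assign each loss particle of $B^V$ to the first family whose core it is adjacent to. Then $B^V(Z';\cdot)$ is the product of the family kernels, times the indicator of three conditions on the families of $Z'$:

- they avoid $V$;
- cores of different families are non-adjacent;
- no loss particle is adjacent to a core of an earlier family.

Call $z\in Z_\circ$ *troubled* if its family takes part in a violation of these conditions when all families are present. If $z$ is untroubled and $I\cap Y_z=\emptyset$, the terms with $z\in Z'$ and $z\notin Z'$ cancel. The surviving terms therefore satisfy
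$$|I|\ge|Z_\circ|-\#\{\text{troubled roots}\}. \tag{7}$$

Now take absolute values. Lemma 6 gives $|E(U\cup I)|\le\exp(C\lambda\ell^{a+3})$. The total weight of $m$ loss particles is at most $(C|Z|)^m/m!$, so we may discard $|Y|>\lambda\ell^{a+4}$.

Fix the discrete choices and the cores of family $0$. By the examples of Section 4, the remaining measure is dominated by a multiple of a probability law in which two-particle cores are emitted independently from their roots, and loss particles are then emitted independently from core particles. All these factors together cost at most $\exp(\lambda\ell^{a+6})$. Only outcomes with slow cores contribute.

Take $q=\ell^{a+7}$. We claim that, outside probability $\varepsilon^{cq}$,
$$\text{few roots are troubled, and }\deg_{\sigma_3}(U\cup Y)\le\ell^C. \tag{8}$$

**The cores.** Regard core particles as lines on $[0,t_{k+1}]$, and restrict $\Gamma$ to steps at most $k$. A fixed slow line $\sigma_0$-meets few roots. The core of any other root in $Z_\circ$ $2\sigma_1$-meets it with probability at most $\varepsilon^c$, by (E). By (U) and a net,
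$$\text{every slow line }\sigma_1\text{-meets few core lines.} \tag{9}$$

Call a family *exceptional* if it is family $0$ or if one of the following holds.

1. Its core $\sigma_1$-meets $\Gamma$ or a ray of $H$ other than its root.
2. Its root is $\sigma_1$-met by the core of another family.
3. Its core $\sigma_2$-meets an earlier core, or its two core lines $\sigma_2$-meet by time $t_k$.

Case 1 has probability at most $\varepsilon^c$, so it occurs fewer than $q$ times. Case 2 is caused only by family $0$ or a family in case 1, and each core line meets few roots. Case 3 has conditional probability at most $\varepsilon^c$ unless an earlier core $\sigma_1$-meets the root. So few families are exceptional.

By (9) and the bound on $\deg_{\sigma_0}(H)$, all but few core lines and rays of $U$ are *separated*. This means that they $\sigma_2$-meet no curve of $\Gamma$, no other ray of $U$, and no other core line, except for the meeting of collision partners after $t_k$.

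**The loss particles.** Condition on the cores. By (E), (U) and a net, we may assume the following.

- Every slow line $\sigma_3$-meets fewer than $q$ loss rays.
- Fewer than $q$ loss rays $\sigma_3$-meet $\Gamma$, a ray of $U$, a core ray or an earlier loss ray.
- Fewer than $q$ loss particles touch, in step $k$, a core line or curve of $\Gamma$ that their parent does not $\sigma_2$-meet.

The first two statements, together with (9) and separation, give the degeneracy bound in (8). A family with separated core lines can be troubled only through a particle counted in the third statement. By (9), each such particle affects few families. This proves (8).

The excluded event contributes at most $\exp(-c\lambda\ell^{a+7})$. Off that event, (7) and (8) give
$$\ell^b-\ell^C\le|U\cup I|\le\lambda\ell^C,\qquad\deg_{r_k}(U\cup I)\le\ell^C .$$
Apply the induction hypothesis with a parameter larger than $C$ and $a+7$, and then choose $b$ large. This proves (a).

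For (b), choose $\gamma<\gamma_1<\gamma_2<\gamma_3<1$. Discard $|I|>\lambda^{\gamma_1}$ and then $|Y|>\lambda^{\gamma_2}$, as above. The remaining factors cost $\exp(C\ell\lambda^{\gamma_2})$, and $Z_*$ is empty. Take $q=1$; the two net estimates are not needed. Outside probability $\varepsilon^c$, no root is troubled and $U\cup Y$ is $r_k$-free. By (7), $U\cup I\ne\emptyset$. Apply the induction hypothesis with $\gamma_3$. ∎

## 6. Disagreement clusters see a Poisson gas

Put $r=r_K$. Let $\mathcal C$ be the set of valid lists with $s(Z)\le2S$ that are connected at some stage. For such a list, $\Gamma$ is its own family of tracks.

**Lemma 8.** *For small $\varepsilon$:*

*(a) $\nu(Z\in\mathcal C:|Z|\le n)\le\mu\lambda^{Cn}$;*

*(b) $\nu(Z\in\mathcal C:|Z|\le\sqrt\lambda,\ Z\text{ is not }r\text{-free})\le\mu\varepsilon^c$;*

*(c) $\nu(Z\in\mathcal C:\deg_r(Z)>\ell^{10})\le\exp(-c\lambda\ell^3)$.*

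*Proof.* Let $|Z|=n$. Start from singletons, and merge two groups at their first contact, breaking ties in any fixed way. This gives a binary tree of groups, each of which evolves alone until it is merged.

Prescribe this tree, the levels, and the step and pair of tracks of each merger. Also prescribe what $\Psi$ does to each entry in each step: discard it, move it freely, or collide it with a specified partner. There are at most $\lambda^{Cn}$ choices. The last prescription removes the dependence on the speed cutoff, so the tracks of a group are now Galilean covariant. We drop configurations for which the prescription cannot be carried out.

Describe each entry by the velocity and time-zero position of its ray. For a merger of $G$ and $G'$, let $(y,u)$ be the difference of these coordinates for two fixed representatives. These differences, together with the coordinates of one entry, form a volume-preserving system of coordinates.

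Contact in the slot starting at $t$ confines $y+tu$ to a ball of radius $\lambda^C\varepsilon$. The centre depends only on $t$ and the internal coordinates of $G$ and $G'$. So the measure of a merger is at most $\lambda^C/\mu$ times a probability law in which the slot, the vector $u\in B_{2\lambda}$, and the point of the ball are independent and uniform. This proves (a).

Work under the product of these laws. Consider a merger in step $k$, and condition on the internal coordinates of both groups. Lemma 5, with $\varrho=r^{1/3}$, gives:

**(M)** Two curves, one fixed in the frame of each group, $2r$-meet at a time $\le t_k$ with probability at most $\varepsilon^c$.

Charge each meeting of a ray with another ray or track to the merger that first unites their entries. The ray ends no later than the start of that merger's step, so (M) applies. By (U), at least $q$ mergers are charged with probability at most $\varepsilon^{cq}$. Taking $q=1$ proves (b).

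For (c), take $q=\ell^3$.

*Claim.* Let $G$ be a group, and let $F$ be a family of at most $\lambda^C$ curves independent of its internal coordinates. Outside probability $\varepsilon^{cq}$, every Galilean image of $F$ with boost at most $\lambda^C$ $r$-meets at most $Cq^2$ rays of $G$.

Call a subgroup *$p$-bad* if, for some image of $F$ and some path from a leaf up to that subgroup, at least $p$ side branches contain a ray that $r$-meets the image. Fix the leaf, and fix the image in a net in the frame of that leaf. Reveal the side branches in ascending order. By (M) and (U), a subgroup is $p$-bad with probability at most $\varepsilon^{cp-C}$.

Fix a constant $p_0$ for which this bound is at most $\varepsilon$. Disjoint subgroups have independent internal coordinates. So outside probability $\varepsilon^{cq}$, the group $G$ is not $q$-bad and does not contain $q$ disjoint $p_0$-bad subgroups.

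Given an image of $F$, mark the rays it meets. A subgroup with at least $2^{p_0}$ marks is $p_0$-bad: always descend into the child with more marks. The minimal subgroups with at least $2^{p_0}$ marks are disjoint, so there are fewer than $q$ of them, and each has fewer than $2^{p_0+1}$ marks. If there are none, the claim is immediate. Otherwise, every remaining mark lies in a side branch, with fewer than $2^{p_0}$ marks, of a path from one of them up to $G$. Each path has fewer than $q$ marked side branches. This proves the claim.

Apply the claim to both sides of every merger, with $F$ the rays and tracks of the other side. Apply it also to the whole list, with $F$ a single line. Outside probability $\varepsilon^{cq}$ we get $\deg_r(Z)\le Cq^3\le\ell^{10}$. The total dominating mass is at most $\exp(C\lambda\ell^2)$, so (c) follows. ∎

Set
$$g^+=f+2\theta M,\qquad g^-=(f-\theta M)_+,\qquad A_j(Z)=\mu\int_{V_j(Z)}g^- .$$
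By Lemma 3, $g^-\le g\le g^+$. Let $P_j(Z)$ be the $\nu$-density of the expected number of unions of components of $L_k$ at stage $j$.

**Proposition 9.** *On $\mathcal C$,*
$$P_j(Z)\le e^{\ell^C}(g^+)^Ze^{-A_j(Z)},$$
*up to an error with $\nu$-integral at most $e^{-\lambda\ell}$. On $\mathcal C\cap\{s\le\sqrt\lambda\}$ the same holds without the factor $e^{\ell^C}$, up to an error with integral at most $\mu/\lambda$.*

*Proof.* By Lemma 4 and inclusion–exclusion, for $V\subset V_j(Z)$,
$$\begin{aligned}P_j(Z)&\le\sum_m\frac{(-\mu)^m}{m!}\int_{V^m}\rho(Z\cup W)\,dW\\&=e^{-\mu\int_Vg}\sum_{H\subset Z}g^{Z\setminus H}\sum_m\frac{(-\mu)^m}{m!}\int_{V^m}E(H\cup W)\,dW .\end{aligned} \tag{10}$$
Here drawing $W\subset V$ does not change the later gas, since those particles are removed anyway.

Up to a null set, $V_j(Z)$ is open. We take $V$ among the countably many finite unions of dyadic boxes, and let it increase to $V_j(Z)$ at the end. All bounds below are uniform in $V$, so the dependence on $Z$ causes no problem with null sets.

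Lists with $\deg_r(Z)>\ell^{10}$ go into the error, by Lemma 8(c) and the bound $P_j\le\rho\le\exp(C\lambda\ell^2)$. For the others, Lemma 6 lets us discard $m>\lambda\ell^4$.

The measure on $W$ is at most $\lambda^{Cm}$ times the law of independent lines emitted from $\Gamma$. Argue as for the loss rays above, with $q=\ell^6$. Then $\deg_r(Z\cup W)\le\ell^{17}$ outside probability $\varepsilon^{cq}$. By Proposition 7(a) with $a=17$, the terms with $|H\cup W|\ge J:=\ell^b$ total at most $\exp(-\lambda\ell^3)$. By Lemma 8(a), this is an acceptable error.

In the remaining terms, $|E(H\cup W)|\le(CJ)^{CJ}M^H$ and $M\le g^+/\theta$. There are at most $(CS)^J$ choices of $H$, and $\mu|V|\le CS$. This proves the first assertion.

For the second, Lemmas 6 and 8(b) let us assume that $Z$ is $r$-free. The terms with $m>\lambda^{2/3}$ total at most $2^{-\lambda^{2/3}}\lambda^{C\sqrt\lambda}$. For smaller $m$, the list $Z\cup W$ is $r$-free outside probability $\varepsilon^c$. By Proposition 7(b), the terms with $H\cup W\neq\emptyset$ total at most
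$$\lambda^{C\lambda^{2/3}}\big(\varepsilon^c+e^{-\lambda^{3/4}}\big).$$
Integrate using Lemma 8(a). The term $H=W=\emptyset$ gives the main bound. ∎

## 7. The generating function of disagreement clusters

**Proposition 10.** *There is $\theta_0>0$ such that, for $0<\theta\le\theta_0$ and $\delta>0$, the following holds if $R$ is large, then $h$ small, then $\varepsilon$ small. For every slot $j$,*
$$\frac1\mu\int(g^+)^Ze^{-A_j(Z)}\,s(Z)e^{\theta s(Z)}\,d\nu\le\delta ,$$
*where the integral is over lists with $s\le2S$ that are reduced and non-basic in the step of that slot, and connected at stage $j$.*

*Proof.* In this proof $C$ and $C_1$ are independent of $\theta\le1$, $R$ and $h$, and $C_\theta$ is independent of $R$ and $h$. Errors of the form $\lambda^C\tau^2$ may depend on all parameters. Write $\langle F\rangle=\mu^{-1}\int F\,d\nu$, the integral being over lists with $s\le2S$ that are reduced in the current step.

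**Auxiliary links.** The sets $V_j$ of different components can overlap, so $e^{-A_j}$ does not factorize. We compensate with random links. For an entry $a$, let $V_j(a)$ be the part of $V_j(Z)$ due to its tracks, and put
$$O_j(a,b)=C_0\,\mu\int_{V_j(a)\cap V_j(b)}M .$$
Give each pair an independent exponential variable of mean one, and link the pair once $O_j(a,b)$ exceeds it. Let $p_j(Z)$ be the probability that contacts and links together connect $Z$ at stage $j$. Put
$$w_j(Z)=p_j(Z)\,(g^+)^Ze^{-A_j(Z)} .$$
Note that $p_j(Z)=1$ if $Z$ is connected by contacts.

Suppose $Z=Z_1\sqcup\dots\sqcup Z_n$, with no contact between the parts by stage $j-1$. Let $O$ be the sum of $O_{j-1}(a,b)$ over pairs in different parts. The parts are the components for contacts and links with probability $e^{-O}\prod_i p_{j-1}(Z_i)$. Bonferroni's inequality gives $A_{j-1}(Z)\ge\sum_i A_{j-1}(Z_i)-O$. Therefore
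$$w_j(Z)\le\sum_{\{Z_1,\dots,Z_n\}}\Pi(Z_1,\dots,Z_n)\,e^{-(A_j-A_{j-1})(Z)}\prod_iw_{j-1}(Z_i). \tag{11}$$
The sum is over such partitions, and $\Pi$ is the conditional probability that slot $j$ connects the parts. It is invariant under a common translation. Each part is again reduced.

**Translations.** Choose $\eta=\eta(\theta)\in(0,1/4)$ so that translating $f$ by at most $\eta$ changes it by at most $\theta M$. Put $w_j^*(Z)=\sup_{|y|\le\eta}w_j(Z+y)$. Then
$$\sup_yw_j^*(Z+y)\le C\eta^{-d}\int w_j^*(Z+y)\,dy.$$
Since $\nu$ is translation invariant, every $\chi\ge0$ satisfies
$$\langle w_j^*\chi\rangle\le C_\theta\Big\langle w_j^*\int\chi(\cdot+y)\,dy\Big\rangle. \tag{12}$$

Let $\kappa(t)\le\beta/2$ be a positive decreasing function, chosen below. Put $\phi_j(s)=se^{\kappa(j\tau)s}$ and
$$\mathcal G_j=\langle w_j^*\,\phi_j(s)\,1_{\text{non-basic}}\rangle,\qquad\mathcal G_j'=\langle w_j^*\,s\phi_j(s)\,1_{\text{non-basic}}\rangle .$$
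Initially only fast singletons contribute, so $\mathcal G_0\le Ce^{-\beta R^2/4}$. Passing from one step to the next does not increase $\mathcal G$, because old basic lists cease to be reduced and new singletons are basic.

Basic singletons contribute at most $C$ to $\langle w^*s\phi\rangle$. Regular pairs contribute at most $Ch$, by (4).

Assume $\mathcal G_{j-1}\le1$. We take suprema over translations in (11) and estimate the terms. We write $\mathcal G,\mathcal G'$ for the values at stage $j-1$.

**No change, or contact with one new particle.** Let $Z$ be non-basic, with size $s$, and let $\Delta=V_j(Z)\setminus V_{j-1}(Z)$. A basic singleton $z$ first touches $Z$ in slot $j$ exactly when $z\in\Delta$. These two terms contribute $w_{j-1}^*(Z)$ times at most
$$\phi_j(s)\exp\Big(-\mu\int_\Delta(f-2\theta M)_+\Big)+\mu\int_\Delta(f+3\theta M)(z)\,\phi_j(s+s(z))\,dz .$$
We have $\phi_j(s+a)/\phi_j(s)-1\le(\kappa+1/s)ae^{\kappa a}$. By (4),
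$$\mu\int_\Delta M(z)s(z)e^{\kappa s(z)}\,dz\le C\tau s.$$
After expanding the exponential, the two terms $\mu\int_\Delta f$ cancel. What remains is at most
$$\phi_j(s)\big[1+C\tau((\kappa+\theta)s+1)+\lambda^C\tau^2\big]. \tag{13}$$

**Other mergers of two parts.** Consider parts of sizes $s_1,s_2$, and integrate over their relative translation. By (4), contact costs $C\tau s_1s_2/\mu$.

In the absence of contact, a new link has probability at most $\sum_{a,b}(O_j-O_{j-1})(a,b)$. This counts states that touch one part in slot $j$ and the other somewhere in the step. Two applications of (4) bound its integral by $Ch\tau s_1s_2/\mu$.

Now use (12) and the identity
$$s_1s_2\,\phi(s_1+s_2)=(s_1+s_2)\phi(s_1)\phi(s_2).$$
The contributions, divided by $\tau$, are bounded as follows.

| Parts | Bound |
|---|---|
| two non-basic lists | $C_\theta\mathcal G\mathcal G'$ |
| a non-basic list and a regular pair | $C_\theta h\mathcal G'$ |
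| a non-basic list and a basic singleton, by a link | $C_\theta h\mathcal G'$ |
| a regular pair and a basic list | $C_\theta h$ |
| two basic singletons, by a link | $C_\theta h$ |
| two basic singletons, by contact | $Ce^{-\beta R^2/4}$ |

In the last row only valid non-regular pairs count. Up to a null set such a pair has a fast outgoing velocity, so $|v|^2+|v_*|^2>R^2$.

**Three or more parts.** During one slot, every track stays within $2\lambda\varepsilon$ of its starting point, which is determined by its own part. Replace the tracks in that slot by these balls. This dominates the new connections by independent edges between pairs of parts. Each edge probability has translation integral at most $\lambda^C\tau/\mu$.

Sum over spanning trees, and use (12) and $\phi(\sum s_i)\le n\prod\phi(s_i)$. The total is at most
$$\sum_{n\ge3}\frac{n^{n-1}}{n!}\,C^n(C_\theta\lambda^C\tau)^{n-1}\le\lambda^{C}\tau^2 .$$

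**Closing the estimate.** We have $\phi_j(s)\le\phi_{j-1}(s)(1+\tau\dot\kappa s+\lambda^C\tau^2)$. Collecting the terms gives
$$\begin{aligned}\mathcal G_j\le\mathcal G&+\tau\big[\dot\kappa+C_1(\kappa+\theta)+C_\theta(\mathcal G+h)\big]\mathcal G'\\&+\tau\big[C_1\mathcal G+C_\theta h+C_1e^{-\beta R^2/4}\big]+\lambda^C\tau^2 .\end{aligned}$$
This inequality takes the place of the Hamilton–Jacobi equation of [1].

Choose $\kappa(t)=\frac\beta2e^{-(2C_1+1)t}$ and $\theta_0=\min(1,\kappa(T))$. The first bracket is nonpositive as long as $C_\theta(\mathcal G+h)\le\theta$. While this holds, Gronwall's lemma gives
$$\mathcal G_j\le e^{C_1T}\big(C(1+T)e^{-\beta R^2/4}+C_\theta hT+o(1)\big).$$
Choose $R$, then $h$, then $\varepsilon$, so that this bound is below $\min(1,\delta)$ and preserves the condition. Induction on $j$ finishes the proof, since $\kappa\ge\theta$. ∎

## 8. Proof of Theorem 1

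It suffices to treat $t=T$: for $0<t<T$ replace $T$ by $t$, and for $t=0$ use the level-zero estimates of Section 5. Fix $\theta\le\theta_0$ and $\delta>0$. Choose $R$ and $h$ as in Lemma 3 and Proposition 10.

**There are no large components.** Let $\mathcal B$ be the event that some component of some $L_k$ reaches size $S$. With probability tending to one, every initial particle has size less than $S$.

In that case, consider the first slot $j$ in which size $S$ is reached. Merge the components of stage $j-1$ chronologically, two at a time, and stop when a group reaches size $S$. This gives a union $Z$ of those components with $S\le s(Z)<2S$. Evolved alone, $Z$ is connected at stage $j$. It is reduced and non-basic, and $A_j(Z)\le A_{j-1}(Z)+1$ by (4). Propositions 9 and 10 give
$$\mathbb P(\mathcal B)\le o(1)+\frac T\tau\Big(e^{\ell^C}\mu\,\delta\,e^{-\theta\lambda\ell}+e^{-\lambda\ell}\Big)\longrightarrow0 .$$

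**The disagreement is small.** Split the non-basic components at the final stage according to whether $s\le\sqrt\lambda$. The same two propositions give
$$\frac1\mu\,\mathbb E[D\,1_{\mathcal B^c}]\le\delta+\lambda^{-1/2}+\delta e^{\ell^C-\theta\sqrt\lambda}+o(1)=\delta+o(1). \tag{14}$$

**The reference gas is chaotic.** Take $\Gamma=V=\emptyset$. For fixed $n$, the volume of the slow $n$-tuples of level $K$ that are not $r$-free tends to zero. By Proposition 7(b) and Lemma 6, the $n$-point function of $\xi_K$ differs from $g_K^{\otimes n}$ by $o(1)$ in $L^1$. The cases $n=1,2$ give
$$\frac1\mu\sum_{z\in\xi_K}\psi(z)-\int g_K\psi\longrightarrow0\quad\text{in }L^2 .$$

The variable $s(\xi_0)/\mu$ is bounded in every $L^p$, $p<\infty$, and dominates both empirical averages. So $\mathcal B$ contributes $o(1)$. Combining (5), (14) and Lemma 3,
$$\limsup_{\varepsilon\to0}\ \mathbb E\Big|\frac1\mu\sum_i\psi(z_i(T))-\int f(T)\psi\Big|\le2\delta+C\theta .$$
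The left side does not depend on $\delta$ or $\theta$, so it is zero.

Finally, let $\mathcal N=|\xi_0|$. The normalized $n$-th factorial measures of the two gases differ in total variation by at most
$$2n\,\mu^{-n}\,\mathbb E[\min(D,\mathcal N)\,\mathcal N^{n-1}].$$
By (14) and Cauchy–Schwarz, this is at most $C_n\sqrt\delta+o(1)$. Also $\|g_K^{\otimes n}-f(T)^{\otimes n}\|_{L^1}\le C_n\theta$. This proves the second assertion. ∎

## 9. Proof of Corollary 2

Fix $T$. We prove a uniform Gaussian bound for the homogeneous solution on its interval of existence within $[0,T]$. Local existence then continues it to time $T$, and Theorem 1 applies. The use of partial sums below follows Alonso, Cañizo, Gamba and Mouhot, and the passage from moments to pointwise bounds follows Gamba, Panferov and Villani.

**A Gaussian moment.** Let $e_n(a)=\sum_{i=1}^na^i/i!$. This function is increasing and superadditive on $[0,\infty)$, and
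$$e_n(a+a_*)-e_n(a)-e_n(a_*)\le e_{n-1}(a)e_{n-1}(a_*),\qquad e_{n-1}(a)\le\sqrt a\,e_n'(a).$$
Put $b(t)=b_0(1-t/(2T))$ and $m_n(t)=\int f\,e_n(b(t)|v|^2)\,dv$. Collisions do not increase the energy of a pair, so the weak form of (2) gives
$$\dot m_n\le\big(\dot b+C\sqrt b\,m_n\big)\int f\,|v|^2e_n'(b|v|^2)\,dv .$$
For small $b_0$ we have $m_n(0)\le Cb_0$, uniformly in $n$. If also $Cb_0^{3/2}<b_0/(2T)$, then $m_n$ cannot increase. Letting $n\to\infty$ gives $\int fe^{b_0|v|^2/2}\,dv\le C$.

**A pointwise bound.** For fixed $v_*$ and $\omega$, the map $v\mapsto v'$ is affine with determinant $(1-\alpha)/2>0$. Moreover $|v'|^2\le|v|^2+|v_*|^2$. This change of variables in the weak form of $Q^+$ gives, for $0<b\le b_0/4$,
$$Q^+(e^{-b|\cdot|^2},f)\le C_\alpha(1+|v|)e^{-b|v|^2}\int(1+|v_*|)e^{b|v_*|^2}f(v_*)\,dv_*\le C(1+|v|)e^{-b|v|^2}.$$

Let $\mathcal LF(t)=\int_0^tQ^+(F,f)$. This operator is positive and linear, and $f\le f_0+\mathcal Lf$. Giving up $b/(2n)$ of the Gaussian exponent at each iteration yields
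$$\mathcal L^n\big(e^{-b|\cdot|^2}\big)\le\frac{(C_bT\sqrt n)^n}{n!}\,e^{-b|v|^2/2}.$$
On compact subintervals of its lifespan, $f$ has some Gaussian bound, so $\mathcal L^nf\to0$. Hence
$$f\le\sum_n\mathcal L^nf_0\le C_Te^{-b_0|v|^2/8},$$
which is the required bound.

**Haff's law.** Mischler and Mouhot [11, Theorem 1.2] prove the following. For $d=3$, constant $\alpha\in(0,1)$, and a centred initial probability density in $L^p$ for some $p>1$ with a finite third moment, the energy of the homogeneous solution lies between $c(1+t)^{-2}$ and $C(1+t)^{-2}$. Theorem 1 with $\psi=|v|^2$ transfers these bounds to the particle system. ∎
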